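# Sharp Hellinger rates for the multivariate Grenander estimator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pavlides and Wellner conjectured that the maximum likelihood estimator of a bounded, compactly supported scale mixture of uniform densities has squared Hellinger error $n^{-2/3}$, up to logarithms, in every dimension $d$. We prove the conjecture for $d=2$ and disprove it for every $d\ge3$. The worst-case risk has exact order $n^{-2/3}(\log n)^{4/3}$ for $d=2$ and $n^{-d/(2d-1)}$ for $d\ge 3$. For densities bounded away from zero, the exact order is $n^{-2/3}(\log n)^{(2d-1)/3}$. In all cases the maximum likelihood estimator is minimax up to a constant.

## 1. Introduction

A density $g$ on $(0,\infty)^d$ is a *scale mixture of uniforms* if, for some probability measure $G$,
$$g(x)=\nu_g([x,\infty)),\qquad d\nu_g(y)=\frac{dG(y)}{y_1\cdots y_d}.$$
Let $\mathcal P$ be the class of these densities. Given an i.i.d. sample $X_1,\dots,X_n$ from $f\in\mathcal P$, let $\hat f_n$ be the maximum likelihood estimator (MLE) over all of $\mathcal P$. Write $h^2(f,g)=\int(\sqrt f-\sqrt g)^2$.

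For $d=1$, $\hat f_n$ is Grenander's estimator, and $h^2(\hat f_n,f)=O_P(n^{-2/3})$ for bounded, compactly supported $f$ [13]. Pavlides and Wellner [10] introduced the multivariate estimator and proved that it exists and is consistent. Their Conjecture 2, repeated in [8, §5.3], says that for every bounded, compactly supported $f\in\mathcal P$,
$$h^2(\hat f_n,f)=O_P\big(n^{-2/3}(\log n)^{\gamma_d}\big).\tag{1.1}$$

By scaling we may take the support inside $\Omega=(0,1]^d$. For $0\le b<1<B$, let $\mathcal P(b,B)$ be the set of $f\in\mathcal P$ that vanish off $\Omega$ and satisfy $b\le f\le B$ on $\Omega$.

**Previous results.** The best known bounds are due to Kim, Kur and Guntuboyina [9]. They proved (1.1) with $\gamma_d=4d-2$ when $b>0$, and also under weaker positivity conditions such as integrability of a negative power of $f$. They proved a minimax lower bound of order $n^{-2/3}(\log n)^{(d-1)/3}$. The conjecture as stated remained open for every $d\ge2$. In the related lattice regression problem, Fang, Guntuboyina and Sen [6] proved the upper bound $n^{-2/3}(\log n)^{(2d-1)/3}$ for least squares.

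**New results.** Infima below run over all estimators. Implied constants depend only on $d,b,B$.

**Theorem 1.** *For every $B>1$,*
$$\inf_{\tilde f_n}\sup_{f\in\mathcal P(0,B)}\mathbb E\,h^2(\tilde f_n,f)\ \asymp\sup_{f\in\mathcal P(0,B)}\mathbb E\,h^2(\hat f_n,f)\ \asymp\begin{cases}n^{-2/3}(\log n)^{4/3},&d=2,\\ n^{-d/(2d-1)},&d\ge3.\end{cases}$$

The slow rate also occurs at a single density that does not depend on $n$.

**Theorem 2.** *Let $d\ge3$ and $B>1$. For every sequence of estimators $\tilde f_n$ there is $f\in\mathcal P(0,B)$ such that, almost surely,*
$$\liminf_{n\to\infty}\ n^{d/(2d-1)}(\log n)^4\,h^2(\tilde f_n,f)>0 .$$

Since $d/(2d-1)<2/3$ for $d\ge3$, **conjecture (1.1) holds if and only if $d\le2$.** We also close the logarithmic gap left in [9].

**Theorem 3.** *For $d\ge2$ and $0<b<1<B$,*
$$\inf_{\tilde f_n}\sup_{f\in\mathcal P(b,B)}\mathbb E\,h^2(\tilde f_n,f)\ \asymp\sup_{f\in\mathcal P(b,B)}\mathbb E\,h^2(\hat f_n,f)\ \asymp\ n^{-2/3}(\log n)^{(2d-1)/3}.$$

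The lower bound in Theorem 3 uses the recent solution of the small ball problem for the Brownian sheet [2]. Nothing else here depends on [2].

The case $d\ge3$ of Theorem 1 rests on an entropy theorem. Let $\mathcal S$ be the class of survival functions $x\mapsto\nu([x,\infty))$, $x\in\Omega$, of measures $\nu$ on $\Omega$ with mass at most one. Let $H(\varepsilon,\mathcal A)$ be the logarithm of the least number of brackets of Lebesgue $L_2$ width at most $\varepsilon$ that cover $\mathcal A$. Gao [7] showed that $H(\varepsilon,\mathcal S)$ is at most $\varepsilon^{-1}$ times a logarithmic factor. Taking square roots changes the power.

**Theorem 4.** *For $d\ge3$, as $\varepsilon\to0$,*
$$H(\varepsilon,\{\sqrt F:F\in\mathcal S\})\asymp\varepsilon^{-\beta},\qquad \beta=\frac{2(d-1)}d .$$

Section 8 applies this to multivariate current status data.

The exponent in Theorem 1 has a simple origin. A survival function can vanish to order $d-1$ along an oblique hyperplane. The layer at distance $\delta$ from the hyperplane contains about $\delta^{1-d}$ cubes of side $\delta$. Each has probability about $\delta^{2d-1}$, and they can be perturbed independently. When $\delta^{2d-1}\asymp1/n$ the perturbations cannot be detected, and the loss is of order $\delta^d$. Most of the work is to show that nothing worse happens, with no loss of logarithms.

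## 2. Notation and tools

Throughout, $d\ge2$, $n$ is large, and $L=\log n$. A *box* is a set $T=(p,q]=\prod_i(p_i,q_i]$, with volume $|T|$ and interior $T^\circ$. For a multi-index $k$ put $|k|=\sum k_i$ and $\|k\|=\max k_i$. Rounding mixing measures upward to rational grids gives a countable subclass of $\mathcal P$ that is dense for pointwise and Hellinger convergence, so measurability causes no difficulty.

We often restrict $g\in\mathcal P$ to a box $T=(p,q]$. Push forward the part of $\nu_g$ on $(p,\infty)$ by the map $y\mapsto y\wedge q$. This gives a measure on $T$ of mass $\sup_Tg$ that agrees with $\nu_g$ on $T^\circ$ and has survival function $g$ on $T$. Thus, after rescaling $T$ to $\Omega$, the restriction of $g$ belongs to $(\sup_Tg)\,\mathcal S$.

Fix $f\in\mathcal P(0,B)$ with law $P$, and let $\mathbb P_n$ be the empirical measure. With $0/0=0$, define
$$\psi_g=\frac{g-f}{g+f},\qquad \Delta_A(g)=\int_A\frac{(g-f)^2}{g+f},\qquad Z_A(t)=\mathbb E\sup_{g\in\mathcal P,\ h(g,f)\le t}(\mathbb P_n-P)(\psi_g1_A).$$
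Then $|\psi_g|\le1$, $P(\psi_g^21_A)\le\Delta_A(g)$, and $\Delta_\Omega(g)\le2h^2(g,f)$.

We use four known results.

**(A)** [7, Theorem 1.1] For $\varepsilon\le1$, $H(\varepsilon,\mathcal S)\lesssim\varepsilon^{-1}\log^{2d-2}(e/\varepsilon)$. In particular $H(\varepsilon,\mathcal S)\le C_p\varepsilon^{-p}$ for every $p>1$.

**(B)** [14, Lemma 19.36] Let $\Psi$ be a class of functions with $|\psi|\le1$ and $P\psi^2\le r^2$. Put $W=\sup_\Psi(\mathbb P_n-P)\psi$ and $J=\int_0^r(1+\log N_{[\,]}(\varepsilon,\Psi,L_2(P)))^{1/2}d\varepsilon$. Then $\mathbb EW\lesssim J/\sqrt n+J^2/(r^2n)$.

**(C)** (Talagrand–Bousquet; see [4, Chapter 12].) In the same setting, $W\le2\mathbb EW+C(r\sqrt{u/n}+u/n)$ with probability at least $1-e^{-u}$.

**(D)** [9, Theorem 2.1, with $\eta=2/3$] If $2Z_\Omega(t)\le t_0^{2/3}t^{4/3}$ for all $t\ge t_0$, then $\mathbb Eh^2(\hat f_n,f)\le2t_0^2+72/n$. The same holds for the MLE over any convex class of densities containing $f$.

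Since $h\le\sqrt2$, to prove $\mathbb Eh^2(\hat f_n,f)\lesssim t_n^2$ for some $t_n\ge n^{-1/3}$ it suffices to show
$$Z_\Omega(t)\lesssim t_n^{2/3}t^{4/3}\qquad(t_n\le t\le\sqrt2).\tag{2.1}$$

Competing densities $g$ can be unbounded near the coordinate hyperplanes. We therefore split $\Omega$ into blocks $D_k=\prod_i(2^{-k_i},2^{1-k_i}]$, $k_i\ge1$. The box $\prod_i(0,2^{-k_i}]$ lies below $D_k$ and has the same volume. Integrating $g\le2f+2(\sqrt g-\sqrt f)^2$ over it shows that $h(g,f)\le t$ implies
$$|D_k|\sup_{D_k}(f+g)\le a_k:=3B|D_k|+2t^2.\tag{2.2}$$

We retain only the $O(L^d)$ blocks with $|D_k|\ge n^{-3/4}$. The others have total probability $O(L^{d-1}n^{-3/4})$, which is negligible in (2.1). So it suffices to bound $\sum_kZ_{D_k}(t)$ over the retained blocks. For each fixed $\gamma>0$, these satisfy
$$\sum_ka_k^\gamma\lesssim1+L^dt^{2\gamma}.\tag{2.3}$$

## 3. Upper bounds for $d\ge3$

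### 3.1 Localizing a survival function on an upper set

We need to describe a survival function economically on the set where it is small. That set can have a complicated boundary. The following identity handles it.

A *dyadic box of shape* $l\in\mathbb N_0^d$ is a product of left-open dyadic subintervals of $(0,1]$ with lengths $2^{-l_i}$. Let $Q_l(y)$ be the one that contains $y$. If $T$ has shape $l$ and $e\in\{0,1\}^d$ satisfies $e\le l$, let $T^e$ be the dyadic box of shape $l-e$ containing $T$. Let $\widehat T$ be the largest of the boxes $T^e$. A set $U\subset\Omega$ is an *upper set* if $x\in U$ and $x\le y\in\Omega$ imply $y\in U$.

**Lemma 5.** *Let $U$ be an upper set that is a union of dyadic cubes of side $2^{-K}$. For dyadic boxes $T$ of shape $l\in\{0,\dots,K\}^d$ put*
$$\mu(T)=\sum_{e\in\{0,1\}^d,\ e\le l}(-1)^{|e|}\,1\{T^e\subset U\}.$$

*(i) For every finite measure $\nu$ on $\Omega$ and every $x\in U$,*
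$$\nu([x,\infty))=\sum_T\mu(T)\,1_{\widehat T}(x)\,\nu(T\cap[x,\infty)).\tag{3.1}$$

*(ii) We have $|\mu(T)|\le2^d$, and $\mu(T)\neq0$ implies $T\subset U$. At most $q_l:=2^d\,2^{|l|-\|l\|}$ boxes of shape $l$ have $\mu(T)\ne0$.*

*Proof.* (i) Fix $y\in\Omega$ with $y\ge x$. Let $k_i$ be the first dyadic level that separates $x_i$ from $y_i$, or $K$ if no level up to $K$ does. The $i$th side of $Q_k(y)$ either lies to the right of $x_i$ or is the level-$K$ interval containing $x_i$. So every point of $Q_k(y)$ dominates a point of the level-$K$ cube containing $x$. Hence $Q_k(y)\subset U$.

For $l\in\{0,\dots,K\}^d$, we have $x\in\widehat{Q_l(y)}$ exactly when $l\le k$. Telescoping in each coordinate gives
$$\sum_{T\ni y}\mu(T)1_{\widehat T}(x)=\sum_{l\le k}\mu(Q_l(y))=1\{Q_k(y)\subset U\}=1 .$$
Now integrate over $y\ge x$ with respect to $\nu$.

(ii) Only the count needs proof, and we may assume $l\ne0$. Choose $i$ with $l_i=\|l\|$, and let $\mathbf e_i$ be the $i$th unit vector. If $\mu(T)\ne0$, then for some $e$ with $e_i=0$ we have $T^e\subset U$ and $T^{e+\mathbf e_i}\not\subset U$.

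Fix $e$ and all sides of $T$ except the $i$th. As the $i$th side moves to the right, the boxes $T^e$ contained in $U$ form a final segment. Every member of this segment except possibly the first has its sibling in direction $i$ inside $U$, so that $T^{e+\mathbf e_i}\subset U$. Thus at most one position qualifies. There are at most $2^{d-1}2^{|l|-l_i}$ choices of $e$ and the other sides. ∎

### 3.2 Entropy on a sublevel set

**Lemma 6.** *Let $U\subset\Omega$ be measurable, $N\ge1$, and $1<p<2d-2$. Let $\mathcal A$ consist of the restrictions to $U$ of those $F\in N\mathcal S$ with $F\le1$ on $U$. Then for all $\eta>0$,*
$$H(\eta,\mathcal A)\le C_{d,p}\,N^{1-p/(2d-2)}\,\eta^{-p}.$$

*Proof.* The bound $F\le1$ persists on the upper set generated by $U$, so we may assume that $U$ is an upper set. On each diagonal chain of dyadic cubes of side $2^{-K}$, at most one cube meets $U$ without lying in it. These cubes have total volume at most $d2^{-K}$, which is at most $\eta^2$ for large $K$. On their intersection with $U$ we use the bracket $[0,1]$. We may therefore assume that $U$ is as in Lemma 5, provided our bounds do not depend on $K$.

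Let $\nu$ be the measure of $F$. By (3.1), $F=\sum_lF_l$ on $U$, where $F_l$ collects the boxes of shape $l$ with $\mu(T)\ne0$. This family of boxes does not depend on $F$. Each of them lies in $U$, so $\nu(T)\le\sup_TF\le1$. Their total mass is therefore at most $M_l:=\min(N,q_l)$.

*Claim.* For each $\theta>0$, the functions $F_l$ can be covered by brackets of width $C\theta2^{-\|l\|/2}$ whose number has logarithm at most $CM_l\log(eq_l/M_l)\,\theta^{-p}$.

It is enough to bracket each function $x\mapsto\nu(T\cap[x,\infty))$ on $\widehat T$ with width $\theta|\widehat T|^{1/2}$. Indeed, each point lies in at most $2^d$ of the boxes $\widehat T$, and their volumes sum to $O(2^{-\|l\|})$.

If $\theta\ge1$, the single bracket $[0,1]$ suffices. If $\theta<1$, first record the integers $z_T=\lfloor\nu(T)/\theta\rfloor$. Their sum is at most $Z=\lfloor M_l/\theta\rfloor$. The logarithm of the number of possibilities is thus at most
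$$\log\binom{q_l+Z}{Z}\lesssim\frac{M_l}\theta\log\frac{eq_l}{M_l}.$$
If $z_T=0$, use the bracket $[0,\theta]$. Otherwise the function is a rescaled member of $2z_T\theta\,\mathcal S$, and (A) supplies the brackets at entropy cost $Cz_T^p$. Since $z_T\le1/\theta$, we have $\sum z_T^p\le M_l\theta^{-p}$. This proves the claim.

Put $A_l=M_l\log(eq_l/M_l)\,2^{-p\|l\|/2}$. By the claim, width $C\eta_l$ for $F_l$ costs $CA_l\eta_l^{-p}$. Take $\kappa=1/(p+1)$ and $\eta_l=\eta A_l^\kappa/\sum_{l'}A_{l'}^\kappa$. Adding the brackets gives width $C\eta$ at total cost
$$C\eta^{-p}\Big(\sum_lA_l^\kappa\Big)^{p+1}.$$

For each $\gamma\in(0,1]$ we have $M_l\log(eq_l/M_l)\le C_\gamma N^{1-\gamma}q_l^\gamma$. Summing geometric series in the $d-1$ smaller coordinates of $l$ gives
$$\sum_{\|l\|=j}A_l^\kappa\le C_\gamma\big(N^{1-\gamma}\,2^{(\gamma(d-1)-p/2)j}\big)^\kappa .$$
Use $\gamma=1$ when $2^{(d-1)j}\le N$, and $\gamma=1/(2d-2)$ otherwise. The first bound increases geometrically in $j$ because $p<2d-2$. The second decreases geometrically because $p>1$. At $2^{(d-1)j}=N$, both have order $N^{\kappa(1-p/(2d-2))}$. So $\sum_l A_l^\kappa\lesssim N^{\kappa(1-p/(2d-2))}$, and the lemma follows. ∎

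### 3.3 The upper bound in Theorem 4

Let $0<\varepsilon<1$. Put
$$\lambda_j=2^{-j},\qquad j_*=\beta\log_2(1/\varepsilon),\qquad \varepsilon_j=\frac{\varepsilon}{1+|j-j_*|}.$$
We encode $F\in\mathcal S$ in stages, starting from $U_0=\Omega$.

At stage $j$ we have a set $U_j$, determined by the earlier stages, on which $F\le\lambda_j$. Apply Lemma 6 to $F/\lambda_j$, with $N=1/\lambda_j$ and $\eta=\varepsilon_j/\sqrt{\lambda_j}$. This gives a bracket $0\le F_j^-\le F\le F_j^+$ on $U_j$ with
$$\int_{U_j}(F_j^+-F_j^-)^2\le\lambda_j\varepsilon_j^2 .$$
Set $U_{j+1}=\{x\in U_j:F_j^+(x)\le\lambda_{j+1}\}$.

The entropy cost of stage $j$ is at most
$$C\lambda_j^{p/\beta-1}\varepsilon_j^{-p}=C\varepsilon^{-\beta}\,2^{(j_*-j)(p/\beta-1)}(1+|j-j_*|)^p .$$
Since $d\geq 3$, we have $4/3\le\beta<2<2d-2$. Take $p=5/4$ for $j\le j_*$ and $p=2$ for $j>j_*$. The costs then sum to $O(\varepsilon^{-\beta})$.

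Stop at the first $J$ with $\lambda_J\le\varepsilon^2$. Bracket $\sqrt F$ by $[(F_j^-)^{1/2},(F_j^+)^{1/2}]$ on $U_j\setminus U_{j+1}$ for $j<J$, and by $[0,\varepsilon]$ on $U_J$. On $U_j\setminus U_{j+1}$ we have $F_j^+>\lambda_j/2$. So the squared width of this bracket is at most
$$\sum_{j<J}\frac2{\lambda_j}\int_{U_j}(F_j^+-F_j^-)^2+\varepsilon^2\le2\sum_j\varepsilon_j^2+\varepsilon^2\lesssim\varepsilon^2 .\qquad∎$$

### 3.4 The upper bound in Theorem 1 for $d\ge3$

The function $\psi_g$ is increasing in $g$. Differentiating with respect to $\sqrt g$ gives $\sqrt f\,|\psi_g-\psi_{g'}|\le2|\sqrt g-\sqrt{g'}|$. By (2.2) and Theorem 4, the class $\{\psi_g1_{D_k}:h(g,f)\le t\}$ therefore has $L_2(P)$ bracketing entropy at most $C(\sqrt{a_k}/\varepsilon)^\beta$. By (B),
$$Z_{D_k}(t)\lesssim\frac{a_k^{\beta/4}t^{1-\beta/2}}{\sqrt n}+\frac{a_k^{\beta/2}t^{-\beta}}n.\tag{3.2}$$

Take $t_n=n^{-1/(2+\beta)}$, so that $t_n^2=n^{-d/(2d-1)}$. For $t\ge t_n$, (2.3) gives
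$$\sum_kZ_{D_k}(t)\lesssim\frac{t^{1-\beta/2}}{\sqrt n}+\frac{t^{-\beta}}n+\frac{L^dt}{\sqrt n}+\frac{L^d}n\lesssim t_nt .$$
This implies (2.1). ∎

## 4. Boxes on which $f+g$ is nearly constant

Bound (A) loses too many logarithms for the remaining upper bounds. We instead project onto a hyperbolic cross, as in the theory of small deviations of the Brownian sheet [5].

**Lemma 7.** *Fix $K\ge1$. Let $T\subset\Omega$ be a box and let $\lambda,M,r>0$. Let $\mathcal G$ be the set of $g\in\mathcal P$ with*
$$\lambda/K\le f+g\le\lambda\ \text{ on }T,\qquad(\nu_f+\nu_g)(T^\circ)\le M,\qquad\Delta_T(g)\le r^2 .$$
*Then $\mathbb E\sup_{\mathcal G}(\mathbb P_n-P)(\psi_g1_T)\le C_{d,K}(r\sqrt\Gamma+\Gamma)$, where*
$$\Gamma=\Gamma(T,\lambda,M)=\frac{L^{(2d-1)/3}\,(M^2|T|/\lambda)^{1/3}+L^{(2d-3)/3}\,(\lambda|T|)^{1/3}}{n^{2/3}}+\frac{L^d}n .$$

*Proof.* We may assume that $\mathcal G\neq\emptyset$ and $M\le\lambda$. Put $v=\lambda|T|\le2K$ and $\omega=M/\lambda$. Rescale $T$ to $\Omega$. Then the restriction of $P$ to $T$ has Lebesgue density at most $v$.

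Let $\phi_g=(g-f)/\lambda$ and $u_y=1_{(0,y]}$. The hypotheses and the restriction property in Section 2 give
$$\|\phi_g\|_2^2\le r^2/v,\qquad\phi_g=\int u_y\,d\zeta_g(y),\qquad|\zeta_g|(\Omega)\le1,\qquad|\zeta_g|(\Omega^\circ)\le\omega,$$
for a signed measure $\zeta_g$. Also $|\psi_g-\psi_{g'}|\le2K|\phi_g-\phi_{g'}|$ on $T$. By symmetrization and the contraction principle [4, Chapter 11], it suffices to bound $\mathbb E\sup_{\mathcal G}\mathcal R\phi_g$. Here $\mathcal R\phi=n^{-1}\sum_i\xi_i(\phi1_T)(X_i)$, with independent random signs $\xi_i$.

*The projection.* In one variable, let $E_j$ average over dyadic intervals of length $2^{-j}$. Put $\mathsf D_0=E_0$ and $\mathsf D_j=E_j-E_{j-1}$. The projection $\mathsf D_j$ has rank at most $2^j$. For $u=1_{(0,y]}$ we have $\|\mathsf D_ju\|_2^2\le2^{-j}$ and $\|\mathsf D_ju\|_\infty\le1$.

Let $m,m'\ge0$ be the least integers with
$$2^m\ge(nv\omega^2L^{2-d})^{1/3},\qquad2^{m'}\ge(nvL^{3-d})^{1/3}.$$
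Both are $O(L)$. Define the orthogonal projection
$$\Pi=\sum_{k\in\Lambda}\mathsf D_{k_1}\otimes\dots\otimes\mathsf D_{k_d},\qquad\Lambda=\{|k|\le m\}\cup\{|k|\le m',\ \min_ik_i=0\}.$$
Its rank $R$ satisfies $R\lesssim2^mL^{d-1}+2^{m'}L^{d-2}\lesssim n\Gamma$. Cauchy–Schwarz in an orthonormal basis of its range gives
$$\mathbb E\sup_{\mathcal G}\mathcal R\,\Pi\phi_g\le\frac r{\sqrt v}\sqrt{\frac{vR}n}\lesssim r\sqrt\Gamma .$$

*The remainder.* Put $w_y=u_y-\Pi u_y$. Then
$$\|w_y\|_2^2\le\sum_{|k|>m}2^{-|k|}\lesssim2^{-m}L^{d-1}.$$
If $y\in\Omega\setminus\Omega^\circ$, then some $y_i$ equals $1$ and only indices with $k_i=0$ contribute. In that case $\|w_y\|_2^2\lesssim2^{-m'}L^{d-2}$. The set $\Lambda$ is closed downward, so the sum over $k_d$ telescopes to an averaging operator. Hence $\|w_y\|_\infty\lesssim L^{d-1}$ for all $y$.

Round $y$ up to a point $y^+$ of the grid of mesh $n^{-3}$. The function $u_{y^+}-u_y$ is supported on $d$ grid slabs, and the expected maximum number of observations in a slab is $O(L)$. The kernel of $\Pi$ equals $R$ on the diagonal, so
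$$\|\Pi(u_{y^+}-u_y)\|_\infty\le\sqrt R\,\|u_{y^+}-u_y\|_2\lesssim1/n.$$
Thus rounding costs $O(L/n)$ in expectation. Bernstein's inequality and a union bound over the grid now give
$$\begin{aligned}\mathbb E\sup_{\mathcal G}\mathcal R(\phi_g-\Pi\phi_g)&\le\omega\,\mathbb E\sup_{y\in\Omega^\circ}|\mathcal Rw_y|+\mathbb E\sup_{y\in\Omega\setminus\Omega^\circ}|\mathcal Rw_y|\\&\lesssim\omega\sqrt{\frac{v2^{-m}L^d}n}+\sqrt{\frac{v2^{-m'}L^{d-1}}n}+\frac{L^d}n\lesssim\Gamma .\qquad∎\end{aligned}$$

## 5. The upper bound for $d=2$

### 5.1 A partition lemma

For a survival function $F$ with measure $\nu$ and a box $T$, write $\lambda_T=\sup_TF$ and $M_T=\nu(T^\circ)$.

**Lemma 8.** *Let $d=2$, $F\in\mathcal S$, $0<\tau\le1$, and $\ell=\log(e/\tau)$. Then $\Omega$ can be partitioned into $O(\tau^{-1/3})$ boxes, each labelled light or flat. Light boxes satisfy $\lambda_T|T|\le\tau$. Flat boxes satisfy $\inf_TF\ge\lambda_T/2>0$, and*
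$$\sum_{T\text{ flat}}(\lambda_T|T|)^{1/3}\lesssim\ell,\qquad\sum_{T\text{ flat}}\Big(\frac{M_T^2|T|}{\lambda_T}\Big)^{1/3}\lesssim\ell^{1/3}.\tag{5.1}$$

*Proof.* Let $\alpha_i$ be Lebesgue measure on $(0,1]$ plus the $i$th marginal of $\nu$. Put
$$q_i(u)=\min\{x\in[0,1]:\alpha_i((0,x])\ge u\,\alpha_i((0,1])\}.$$
To each dyadic square $\prod_i(u_i,u_i+s]$ associate the *cell* $\prod_i(q_i(u_i),q_i(u_i+s)]$. We call $s$ its *size* and $(u_1,u_1+s]$ its *index interval*. Empty cells are ignored.

The interior of the $i$th side of a cell has $\alpha_i$-mass at most $2s$. So a cell of size $s$ has area at most $4s^2$, and $F$ oscillates by at most $4s$ on it. The cells of size $s$ lie on fewer than $2/s$ diagonals. If $T$ precedes $T'$ on a diagonal, then $\lambda_{T'}\le\inf_TF$.

Start with $\Omega$. Declare a cell of size $s$ light if $4s^2\lambda_T\le\tau$. Otherwise declare it flat if $\inf_TF\ge\lambda_T/2$. Otherwise split it into its four children and repeat.

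*Number of cells.* A split cell of size $s$ satisfies $\tau/(4s^2)<\lambda_T\le8s$. Hence $s^3>\tau/32$, and only $O(\ell)$ sizes occur. Along a diagonal, $\lambda_T$ drops by a factor of at least two from one split cell to the next. The number of split cells is therefore at most
$$\sum_{s\text{ dyadic},\ s^3>\tau/32}\frac2s\Big(1+\log_2\frac{32s^3}\tau\Big)\lesssim\tau^{-1/3}.$$

*Grouping by slope.* Every flat cell of size $s$ has $\lambda_T\le16s$, since it is $\Omega$ or a child of a split cell. For $u\in\{16,8,4,\dots\}$, let $\mathcal T_u$ be the family of flat cells with $us/2<\lambda_T\le us$, where $s$ is the size of $T$.

For a fixed $s<1$, each diagonal contains at most two parents of such cells. Indeed, if there were three, all values of $F$ on the middle one would lie in $(us/2,us]$, and it would not have been split. So $\mathcal T_u$ has $O(1/s)$ cells of each size $s$. It follows that
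$$\sum_{\mathcal T_u}(\lambda_T|T|)^{1/3}\lesssim\ell u^{1/3},\qquad\sum_{\mathcal T_u}\frac{|T|}{\lambda_T}\lesssim\frac\ell u.\tag{5.2}$$

*Cells of small slope carry little mass.* We claim that
$$\sum_{\mathcal T_u}M_T\le2u.\tag{5.3}$$
Split $\mathcal T_u$ in two according to the parity of $\log_2s$, and work within one part. Let $I$ be maximal among its index intervals. Let $T=(p,q]$ be its lowest cell with index interval $I$, and put $s=|I|$.

Any other cell $T'$ in this part with index interval inside $I$ lies entirely above or entirely below $T$. If it lay below, its size would be at most $s/4$. This would give $\lambda_{T'}\le us/4<\lambda_T/2\le\inf_TF$, contradicting monotonicity. Hence all these cells lie in the quadrant $(p,\infty)$, whose $\nu$-mass is $\lambda_T\le u|I|$. The maximal intervals $I$ are disjoint, so each part has mass at most $u$. This proves (5.3).

By Hölder's inequality, (5.2) and (5.3),
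$$\sum_{\mathcal T_u}(M_T^2|T|/\lambda_T)^{1/3}\lesssim u^{2/3}(\ell/u)^{1/3}=(u\ell)^{1/3}.$$
Summing over $u$ gives both bounds in (5.1). ∎

### 5.2 The upper bound in Theorem 1 for $d=2$

Put $\tau=L^2/n$ and $t_n^2=\tau^{2/3}=n^{-2/3}L^{4/3}$. Our partition will depend on $g$, so we first make Lemma 7 uniform over boxes.

Call a box a *grid box* if its corners lie in $n^{-1}\mathbb Z^2$. By Bernstein's inequality, (C) with $u=CL$, and a union bound over polynomially many cases, the following statements hold together with probability at least $1-1/n$.

1. Every horizontal or vertical grid strip of width $1/n$ contains $O(L)$ observations.
2. Every grid box with $P(T)\le\tau$ has $\mathbb P_n(T)\lesssim\tau$.
3. For every grid box and all powers of two $\lambda,M,r\in[n^{-3},n^2]$, the supremum in Lemma 7 with $K=4$ is $O(r\sqrt\Gamma+\Gamma)$.

Work on this event. Fix a retained block $D_k$ and a density $g$ with $h(g,f)\le t$. By (2.2), the function $(f+g)|D_k|/a_k$ on $D_k$ is a rescaled member of $\mathcal S$. Apply Lemma 8 to it with threshold $\tau/a_k$. This threshold is at most $1$, and $\ell\lesssim L$.

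Now let $\lambda_T$ and $M_T$ refer to $f+g$ in the original coordinates, and put $\Gamma_T=\Gamma(T,\lambda_T,M_T)$. We have a partition of $D_k$ into $O((a_k/\tau)^{1/3})$ boxes. Its light boxes satisfy $\lambda_T|T|\le\tau$, and by (5.1),
$$\sum_T\tau+\sum_{T\text{ flat}}\Gamma_T\lesssim a_k^{1/3}\Big(\tau^{2/3}+\frac{L\cdot L^{1/3}+L^{1/3}\cdot L}{n^{2/3}}\Big)\lesssim a_k^{1/3}t_n^2.\tag{5.4}$$

Replace each $T$ by the largest grid box inside it, possibly empty. The part removed lies in four strips, so by statement 1 this changes $(\mathbb P_n-P)(\psi_g1_T)$ by $O(L/n)$.

If $\lambda_T|T|\le\tau$, statement 2 gives $(\mathbb P_n-P)(\psi_g1_T)\lesssim\tau$. Otherwise $T$ is flat and $1/n\le\lambda_T\le n$. Round $\lambda_T$, $M_T$ and $\Delta_T(g)^{1/2}$ up to powers of two that are at least $n^{-3}$. Since $\Gamma_T\ge\tau$, statement 3 gives
$$(\mathbb P_n-P)(\psi_g1_T)\lesssim\sqrt{\Delta_T(g)\Gamma_T}+\Gamma_T .$$

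Sum over $T$, using Cauchy–Schwarz, (5.4), and $\sum_T\Delta_T(g)\le2t^2$. The exceptional event adds at most $2/n$ to the expectation. We obtain
$$Z_{D_k}(t)\lesssim a_k^{1/6}t_nt+a_k^{1/3}t_n^2.\tag{5.5}$$
For $t\ge t_n$, (2.3) now gives
$$\sum_kZ_{D_k}(t)\lesssim t_nt\,(1+L^2t^{1/3})+t_n^2\,(1+L^2t^{2/3})\lesssim t_n^{2/3}t^{4/3}.$$
This is (2.1). ∎

## 6. Lower bounds

### 6.1 A common construction

Fix $\kappa\in(0,1/2)$ with $(1-\kappa)^{-1}+\kappa\le B$. Let $\nu$ be a measure on $\Omega$ of mass at most one, and put $S_\nu(z)=\nu([z,\infty))$ for $z\in\mathbb R^d$. Define
$$f^\nu(x)=c_\nu1\{x_1\le1-\kappa\}+\kappa S_\nu(z),\qquad z_i=\frac{x_i-1+\kappa}\kappa,\quad x\in\Omega,$$
where $c_\nu$ makes the integral one. Then $1\le c_\nu\le(1-\kappa)^{-1}$, so $f^\nu\in\mathcal P(0,B)$. On the corner cube $\{z\in\Omega\}$ we have $f^\nu=\kappa S_\nu$. We work there in the coordinates $z$, which affects only constants.

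Put $s(z)=1-\sum_iz_i$. For $2^j\ge4d$, define *layer $j$* to be the family of cubes $2^{-j}(a+\Omega)$ with $a\in\mathbb N_0^d$ and $|a|=2^j-2d$. It has $N_j\asymp2^{j(d-1)}$ cubes. On them $d2^{-j}\le s(z)<2d2^{-j}$, so the layers are disjoint.

Suppose that $\nu$ is carried by the layers and gives mass $w_j/N_j$ to each cube of layer $j$, where $\sum_jw_j\le1$. Then
$$S_\nu(z)\le C_d\,s(z)^{d-1}\qquad(z\in\Omega,\ s(z)>0).\tag{6.1}$$
To see this, note that points of the layers that dominate $z$ lie in $z+[0,s(z)]^d$. They can belong to layer $j$ only if $2^js(z)\ge1$. In that case they meet $O((2^js(z))^{d-1})$ cubes of the layer, with total mass $O(w_js(z)^{d-1})$. Summing over $j$ gives (6.1).

### 6.2 Dimension $d\ge3$: Theorems 1, 2 and 4

Attach independent uniform signs $\sigma_Q$ to all cubes. On a cube $Q$ of layer $j$, let $\nu_\sigma$ have density
$$\frac{w_j}{N_j|Q|}\Big(1+\sigma_Q\prod_i\cos(2\pi2^jz_i)\Big).$$
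The sign $\sigma_Q$ enters $S_{\nu_\sigma}$ only through the term
$$\sigma_Q\,\frac{w_j}{N_j}\,1_Q(z)\prod_i\frac{-\sin(2\pi2^jz_i)}{2\pi},$$
which has integral zero. So $\sigma_Q$ affects $f_\sigma:=f^{\nu_\sigma}$ only on $Q$. Let $f_\pm$ be the two possible restrictions of $f_\sigma$ to $Q$, and put $\delta=2^{-j}$. By (6.1),
$$P_\sigma(Q)\le C_0\delta^{2d-1},\qquad\int_Q(\sqrt{f_+}-\sqrt{f_-})^2\gtrsim\frac{(w_j/N_j)^2\delta^d}{\delta^{d-1}}\asymp w_j^2\delta^{2d-1}.\tag{6.2}$$
The constants do not depend on the weights.

Choose $j=j(n)$ minimal with $C_0\delta^{2d-1}\le1/(8n)$. The number of observations in layer $j$ is binomial with mean at most $N_j/8$. So, with probability at least $1-e^{-cN_j}$, at least half the cubes of the layer are empty.

The likelihood does not involve the signs of empty cubes. Given the data, these signs are therefore still independent and uniform. On each such cube, the Hellinger distance from any estimator $\tilde f_n$ to one of $f_\pm$ is at least half the distance between $f_+$ and $f_-$. By Hoeffding's inequality and (6.2),
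$$h^2(\tilde f_n,f_\sigma)\gtrsim N_jw_j^2\delta^{2d-1}\asymp w_{j(n)}^2\,n^{-d/(2d-1)}\tag{6.3}$$
with probability at least $1-2e^{-cN_j}$ under the joint law of $\sigma$ and the data.

Taking $w_{j(n)}=1$ and all other weights zero proves the lower bound in Theorem 1.

For Theorem 2, take $w_j=j^{-2}$ for all layers, so that $f_\sigma$ does not depend on $n$. We have $j(n)\asymp L$ and $N_{j(n)}\asymp n^{(d-1)/(2d-1)}$. By Borel–Cantelli, (6.3) holds almost surely for all large $n$. By Fubini's theorem, the conclusion of Theorem 2 holds for $f=f_\sigma$, for almost every $\sigma$.

For Theorem 4, put all the weight on one layer $j$. The Varshamov–Gilbert lemma and (6.2) give $e^{cN_j}$ functions $\sqrt{S_{\nu_\sigma}}$ at mutual distances at least $c\delta^{d/2}$. Since $N_j\asymp(\delta^{d/2})^{-\beta}$, this proves the lower bound. ∎

### 6.3 Dimension $d=2$: Theorem 1

Here many layers contribute at once, and each square carries a Riesz product. These products come from Temlyakov's proof [12] of Talagrand's small ball inequality [11].

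For a dyadic rectangle $R\subset\Omega$, let $\chi_R$ be its tensor Haar function, which takes the values $\pm1$ on the four quarters of $R$. Given $m\ge1$ and signs $\sigma_R$, put
$$\rho_\sigma=\prod_{r=0}^m(1+H_r),\qquad H_r=\sum_{R\text{ of shape }(r,m-r)}\sigma_R\chi_R .$$
A product of Haar functions with distinct shapes $(r,m-r)$ is either zero or $\pm$ the Haar function of the intersection of the rectangles. Since $|H_r|=1$, it follows that $\rho_\sigma$ is a probability density. Also $\rho_\sigma-1$ is a combination of Haar functions.

For $R$ of shape $(r,m-r)$, the coefficient of $\sigma_R$ in $\rho_\sigma$ is $\chi_R\prod_{r'\ne r}(1+H_{r'})$. Let $\Phi_R$ be the survival function of this signed density. It has two properties.

**(a)** *$\Phi_R$ vanishes outside $R$, and $|\Phi_R|\le2^{-m}$.* The coefficient is a combination of Haar functions of subrectangles of $R$, and the survival function of a Haar function vanishes outside its rectangle. The $L_1$ norm of the coefficient is $\int_R\prod_{r'\ne r}(1+H_{r'})=|R|$. Indeed, every nonconstant term in the product is a Haar function with one side shorter than the corresponding side of $R$, so it integrates to zero over $R$.

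**(b)** *If $e_R$ is the $L_2$-normalized Haar function of the lower left quarter of $R$, then $\mathbb E_\sigma\langle\Phi_R,e_R\rangle^2\gtrsim2^{-3m}$ for uniform signs.* The mean $\mathbb E_\sigma\Phi_R$ is the survival function of $\chi_R$, which is a product of two tent functions. Its inner product with $e_R$ is $\pm(|R|/4)^{3/2}/16$. Now apply Jensen's inequality.

Let $J=\lfloor\frac16\log_2n\rfloor$. Let $m_*$ be the least integer with
$$\gamma:=2^{-3m_*}J^{-2}\le c_1/n,$$
where $c_1$ is a small constant. Define $\nu_\sigma$ as follows. Spread mass $1/2$ uniformly on the segment $\{z\in\Omega:s(z)=0\}$. Give each layer $j=3,\dots,J+2$ the weight $w_j=1/(2J)$. Within each square of layer $j$, distribute the mass by a rescaled Riesz product with $m=m_*-j\asymp L$, using independent uniform signs.

With $\delta=2^{-j}$, each square of layer $j$ has mass $\pi_j\asymp\delta/J$. The segment contributes $s(z)_+/2$ to $S_{\nu_\sigma}$ on $\Omega$. Together with (6.1), this gives $f_\sigma\asymp\delta$ on layer $j$.

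By (a), flipping one sign changes $S_{\nu_\sigma}$ by at most $2\pi_j2^{-m}$, on a set of area $\delta^22^{-m}$. This contributes at most
$$C\pi_j^2\,\delta\,2^{-3m}\asymp\gamma$$
to the squared Hellinger distance. The constant $c_\nu$ changes by $O(\pi_j\delta^22^{-2m})$, whose square is also $O(\gamma)$. If $c_1$ is small, the two laws of the sample are therefore within $1/2$ in total variation.

Given an estimator $\tilde f_n$, truncate it on each layer at the upper bound $C\delta$ for $f_\sigma$, and call the result $\bar f$. Rescale and renormalize the functions $e_R$ to each square. They form an orthonormal system, so Bessel's inequality gives
$$h^2(\tilde f_n,f_\sigma)\gtrsim\sum_j2^j\sum_{R\text{ in layer }j}\langle\bar f-f_\sigma,e_R\rangle^2 .$$

Suppose a parameter takes the values $\theta\pm a$ under two laws that are within $1/2$ in total variation. Then every estimator of it has average squared error at least $a^2/2$. Apply this to $\langle f_\sigma,e_R\rangle$, conditionally on all signs except $\sigma_R$, and then use (b). Each term of the last sum, including its factor $2^j$, has expectation at least $c\,\delta^{-1}\pi_j^2\delta^22^{-3m}\asymp\gamma\asymp1/n$.

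The number of terms is
$$\sum_jN_j(m+1)2^m\asymp JL\,2^{m_*}\asymp n^{1/3}L^{4/3}.$$
The average risk is therefore at least $cn^{-2/3}L^{4/3}$. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

Put $t_n^2=n^{-2/3}L^{(2d-1)/3}$.

*Upper bound.* Let $t_n\le t\le\sqrt2$. If $|D_k|\ge t^2$, then (2.2) gives $b\le f+g\le5B$ on $D_k$. Lemma 7 applies with $\lambda=M=5B$, $K=5B/b$ and $r^2=2t^2$. Here $\Gamma\lesssim|D_k|^{1/3}t_n^2+L^d/n$, so these blocks contribute $O(t_nt)$ in total.

On each of the other retained blocks, $a_k\lesssim t^2$. Use (3.2) if $d\ge3$. If $d=2$, use (5.5), where $t_n$ stands for $n^{-1/3}L^{2/3}$. Either bound gives $Z_{D_k}(t)\lesssim L^2n^{-1/3}t^{4/3}$. There are $O(L^d)$ such blocks, and $L^{d+2}n^{-1/3}\lesssim t_n^{2/3}$. So (2.1) holds.

*Lower bound.* Consider the operator $V:L_2([0,1]^d)\to C([0,1]^d)$ given by $V\phi(y)=\int_{[0,y]}\phi$. By [2, Theorem 1.2], its $k$th entropy number has order $k^{-1}(\log k)^{d-1/2}$. For an operator on a Hilbert space, the metric entropies of the operator and its adjoint agree up to universal constants in the value and the radius [1].

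The adjoint of $V$ sends a signed measure to its survival function. The image of its unit ball contains $\mathcal S$ and is contained in $\mathcal S-\mathcal S$. Hence the $L_2$ packing entropy of $\mathcal S$ satisfies
$$\mathcal H(\varepsilon)\asymp\varepsilon^{-1}\log^{d-1/2}(1/\varepsilon).$$
This link between $\mathcal S$ and the Brownian sheet is due to Blei, Gao and Li [3].

For a large constant $A$ and all small $\varepsilon$, we have $\mathcal H(A\varepsilon)\le\mathcal H(\varepsilon)/2$. So some ball of radius $A\varepsilon$ contains $e^{\mathcal H(\varepsilon)/2}$ members of $\mathcal S$ that are $\varepsilon$-separated. A fixed fraction of them have integrals within $\varepsilon/2$ of one another.

For these $F$, consider the densities $1+c(F-\int F)$, where $c=\min(1-b,B-1)$. They belong to $\mathcal P(b,B)$. Their pairwise squared Hellinger distances and Kullback–Leibler divergences have order $\varepsilon^2$. Take $\varepsilon$ to be a small multiple of $t_n$, so that $n\varepsilon^2$ is a small multiple of $\mathcal H(\varepsilon)$. Fano's inequality gives the lower bound. ∎

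## 8. Multivariate current status data

Let $Y\in\Omega$ have an unknown distribution. Let $W$ be independent of $Y$, with a fixed density on $\Omega$ that is bounded above and away from zero. One observes $n$ independent copies of $(W,1\{Y_1\le W_1\},\dots,1\{Y_d\le W_d\})$.

Gao and Wellner [8] proved the squared Hellinger rate $n^{-2/3}(\log n)^{(5d-4)/3}$ for the MLE of the law of the observations. They assumed that $Y$ has a density bounded above and away from zero. Without that assumption the rate changes.

**Corollary 9.** *For $d\ge3$, over all distributions of $Y$, the minimax squared Hellinger risk and the worst-case risk of the MLE both have order $n^{-d/(2d-1)}$.*

*Proof.* After reflecting coordinates, each of the $2^d$ orthant probabilities of $Y$ is a pointwise limit on $\Omega^\circ$ of members of $\mathcal S$. A finite union of brackets is closed under pointwise limits. So by Theorem 4 the model has Hellinger bracketing entropy $O(\varepsilon^{-\beta})$. The model is convex, and the upper bound follows from (B) and (D) as in Section 3.4.

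For the lower bound, let $Y\sim\nu_\sigma$ as in Section 6.2, with all the weight on one layer $j$. Flipping $\sigma_Q$ changes the orthant probabilities only when $W\in Q$, and then by at most $2/N_j$. So it changes the law of one observation by $O(\delta^{2d-1})$ in total variation. By (6.2), the upper orthant alone contributes at least $c\delta^{2d-1}$ on $Q$ to the squared Hellinger distance. Take $\delta^{2d-1}$ to be a small multiple of $1/n$. Assouad's lemma gives risk at least $cN_j\delta^{2d-1}\asymp n^{-d/(2d-1)}$. ∎

## References

1. S. Artstein, V. Milman and S. Szarek. Duality of metric entropy. *Ann. of Math.* 159 (2004), 1313–1328.
2. D. Bilyk, S. Neumayer and T. Ullrich. The small ball problem for the Brownian sheet: sharp bounds via entropy numbers in $L_\infty$. arXiv:2611.09495 (2026).
3. R. Blei, F. Gao and W. V. Li. Metric entropy of high dimensional distributions. *Proc. Amer. Math. Soc.* 135 (2007), 4009–4018.
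4. S. Boucheron, G. Lugosi and P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
5. T. Dunker, T. Kühn, M. Lifshits and W. Linde. Metric entropy of integration operators and small ball probabilities for the Brownian sheet. *J. Approx. Theory* 101 (1999).
6. B. Fang, A. Guntuboyina and B. Sen. Multivariate extensions of isotonic regression and total variation denoising via entire monotonicity and Hardy–Krause variation. *Ann. Statist.* 49 (2021).
7. F. Gao. Bracketing entropy of high dimensional distributions. In *High Dimensional Probability VI*. Birkhäuser, 2013.
8. F. Gao and J. A. Wellner. Global rates of convergence of the MLE for multivariate interval censoring. *Electron. J. Stat.* 7 (2013). arXiv:1210.0807.
9. A. K. H. Kim, G. Kur and A. Guntuboyina. Convergence rates for estimating multivariate scale mixtures of uniform densities. arXiv:2410.10251.
10. M. G. Pavlides and J. A. Wellner. Nonparametric estimation of multivariate scale mixtures of uniform densities. *J. Multivariate Anal.* 107 (2012), 71–89.
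11. M. Talagrand. The small ball problem for the Brownian sheet. *Ann. Probab.* 22 (1994), 1331–1354.
12. V. N. Temlyakov. Some inequalities for multivariate Haar polynomials. *East J. Approx.* 1 (1995).
13. S. van de Geer. *Empirical Processes in M-Estimation*. Cambridge University Press, 2000.
14. A. W. van der Vaart. *Asymptotic Statistics*. Cambridge University Press, 1998.
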